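\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\w}{\mathbf w}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\newcommand{\pp}{\mathbf p}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
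\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Fourier decay on the Julia set of an arbitrary rational map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a rational map of degree at least $2$ whose Julia set $J$ is not contained in a line. We prove that the equilibrium state of every hyperbolic H\"older potential, in particular the measure of maximal entropy, has polynomial Fourier decay. Nothing is assumed about the critical orbits. We also prove the explicit bound $\dim_F J\ge \delta^2/1000$, where $\delta$ is the hyperbolic dimension of $J$. For a hyperbolic map, $\delta$ is the Hausdorff dimension of $J$.
\end{abstract}

\section{Introduction}

\subsection{Fourier dimension and Julia sets}

The Fourier transform of a probability measure $\mu$ on $\C\simeq\R^2$ is
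$$\widehat\mu(\xi)=\int e^{-2\pi i\Re(\overline\xi z)}\,d\mu(z).$$
The \emph{Fourier dimension} $\dim_FE$ of a set $E\subset\R^d$ is the supremum of those $\alpha\in[0,d]$ for which $E$ carries a compactly supported probability measure with $\widehat\mu(\xi)=O(|\xi|^{-\alpha/2})$. It never exceeds the Hausdorff dimension $\dim_HE$. It can be much smaller: it vanishes for a segment in the plane and for the middle-third Cantor set. Nonlinear dynamics is one of the few deterministic sources of Fourier decay, which makes Julia sets a natural test case.

Let $f:\widehat\C\to\widehat\C$ be rational of degree at least $2$, with Julia set $J$. For a H\"older function $\varphi:J\to\R$, the pressure $P(\varphi)$ is the supremum of $h_f(\mu)+\int\varphi\,d\mu$ over the invariant probability measures on $J$. A maximizer is an \emph{equilibrium state}. Write $S_n\varphi=\sum_{j<n}\varphi\circ f^j$. The potential $\varphi$ is \emph{hyperbolic} if $\sup_J\frac1nS_n\varphi<P(\varphi)$ for some $n$. It then has a unique equilibrium state $\mu_\varphi$. This measure has no atoms, so we may regard it as a measure on $\C$ even if $\infty\in J$.

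The potential $0$, which gives the measure of maximal entropy, is hyperbolic for every $f$. If $f$ is hyperbolic, or only topologically Collet--Eckmann, then every H\"older potential is hyperbolic \cite{IR12}.

The \emph{hyperbolic dimension} of $J$ is the supremum of $\dim_HY$ over the compact forward invariant sets $Y\subset J$ on which an iterate of $f$ is uniformly expanding.

\subsection{Earlier work and main results}

Bourgain and Dyatlov \cite{BD17} proved polynomial decay for Patterson--Sullivan measures of convex cocompact Fuchsian groups, using the sum-product theorem of \cite{Bo10}. Sahlsten and Stevens \cite{SS20} extended the method to nonlinear Cantor sets in $\R$. Our starting point is the theorem of Leclerc \cite[Theorem 1.4]{Le23}: if $f$ is hyperbolic and $J$ is not contained in a circle, then equilibrium states of $C^1$ potentials have polynomial Fourier decay.

Polynomial decay has since been proved for self-conformal measures of finite holomorphic iterated function systems, by Algom, Rodriguez Hertz and Wang \cite{ARW24} and by Banaji and Yu \cite{BY26}. Baker, Khalil and Sahlsten \cite{BKS24} treated Gibbs measures of separated conformal systems in any dimension. On the line, see \cite{BB25} for countable self-similar systems and \cite{LPS25} for parabolic systems. Applied to a horseshoe inside $J$, such results yield some measure with some decay. They do not apply directly to the natural measures of a map with, say, recurrent critical points or a Cremer point. Our first theorem does.

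\begin{theorem}\label{main1}
Let $f$ be any rational map of degree at least $2$, and let $\varphi$ be a hyperbolic H\"older potential. If $J$ is not contained in a line, there are $C,\kappa>0$ such that
$$|\widehat{\mu_\varphi}(\xi)|\le C(1+|\xi|)^{-\kappa}\qquad\text{for all }\xi\in\C .$$
If $J$ is contained in a line, the same bound holds for all $\xi$ parallel to that line.
\end{theorem}

For instance, the harmonic measure of a polynomial Julia set has polynomial decay in the plane if and only if that set is not contained in a line. Julia sets in round circles are covered. This does not conflict with the remark on circles in \cite{Le23}, which concerns Fourier coefficients in the angular variable.

The next question is how large the exponent is. In \cite{BD17} it depends only on the dimension, but is not explicit. Explicit exponents are known for Patterson--Sullivan measures of dimension larger than $1/2$ \cite{LS26} and for nonlinear images of self-similar measures \cite{BY25}. Upper bounds for measures on parabolic Julia sets are given in \cite{Fr26}. We know of no earlier lower bound for $\dim_FJ$ in terms of dimension alone, even for hyperbolic maps.

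\begin{theorem}\label{main2}
Let $f$ be any rational map of degree at least $2$, and let $\delta$ be the hyperbolic dimension of $J$. If $J$ is not contained in a line, then
$$\dim_FJ\ge\frac{\delta^2}{1000}.$$
If $J$ is contained in a line, the same bound holds for $J$ seen as a subset of that line.
\end{theorem}

For hyperbolic maps this reads $\dim_FJ\ge(\dim_HJ)^2/1000$. For a polynomial with connected Julia set, the harmonic measure has dimension $1$ \cite{Ma84}, and so $\delta\ge1$ by approximation with horseshoes \cite{PU10}. Thus \emph{every connected polynomial Julia set other than a segment has Fourier dimension at least $1/1000$}.

The hypothesis on $\varphi$ in Theorem \ref{main1} cannot be dropped, and its exponent admits no uniform bound like that of Theorem \ref{main2}.

\begin{proposition}\label{sharp}
\textup{(a)} The map $z^2+1/4$ has a smooth potential with a Dirac mass as an equilibrium state.

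\textup{(b)} For $c\in(-2,0]$, the Julia set of $z^2+c$ is connected and not contained in a line. The best Fourier decay exponent of its harmonic measure tends to $0$ as $c\downarrow-2$.
\end{proposition}

We have not optimized the constant $1000$. We do not know whether $\delta^2$ can be replaced by $\delta$, and we do not decide whether $\dim_FJ=\dim_HJ$.

\subsection{Strategy of the proof}

Neither Dolgopyat's method nor the sum-product theorem is used.

\begin{itemize}
\item In Section 2 we show that a weighted piece of $\mu_\varphi$ is exactly the stationary measure of a countable system of inverse branches with an exponential moment. We combine the counting of good branches from \cite{Ly83,BrD01} with regeneration times in the style of \cite{CFF02}. An inducing scheme with exponential tails for these measures was built in \cite{SUZ15}.
\item Section 3 collects basic estimates for such systems.
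\item In Sections 4 and 5 we follow the scheme of \cite{Ka84,BKS24}: the Fourier transform is small off a sparse set, and the frequencies produced by the dynamics avoid that set. The first step is a version of Khalil's flattening theorem \cite{Kh23}. We prove it directly, by a multiscale central limit argument inspired by \cite{Ho14}. The second step averages over the base point, as in \cite{BD17}.
\item In Section 6 we prove Theorem \ref{main2}. Local entropy averages \cite{HS12} and an entropic Ruzsa inequality \cite{GMT25} upgrade an unspecified decay rate to an explicit entropy bound for derivatives. Conditioning turns that bound into a measure with explicit decay.
\end{itemize}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. The constants $C,c>0$ may change from line to line. We set $\e(z)=\exp(i\Re z)$ and $\widetilde\pi(\xi)=\int\e(\xi x)\,d\pi(x)$. A \emph{circle} is a circle of $\widehat\C$, so it may be a line.

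\section{Thermodynamic formalism on general Julia sets}

\subsection{Transfer operators}

Let $\LL_\varphi u(x)=\sum_{f(y)=x}e^{\varphi(y)}u(y)$, with preimages counted with multiplicity. This operator sends H\"older functions to H\"older functions, possibly of smaller exponent.

\begin{theorem}[\cite{DU91,DPU96}]
Let $\varphi$ be H\"older with $\sup_J\varphi<P(\varphi)$. Then $\varphi$ has a unique equilibrium state. It equals $\varrho\,\mathfrak m$, where $\LL_\varphi^*\mathfrak m=e^{P(\varphi)}\mathfrak m$, and $\varrho$ is a positive H\"older function with $\LL_\varphi\varrho=e^{P(\varphi)}\varrho$.
\end{theorem}

A hyperbolic potential $\varphi$ is cohomologous to $\frac1nS_n\varphi$, to which this theorem applies for a suitable $n$. After adding $\log\varrho-\log\varrho\circ f-P(\varphi)$, we may assume that $\mu=\mu_\varphi$ and $\LL=\LL_\varphi$ satisfy
\begin{equation}\label{norm}
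\LL1=1,\qquad \LL^*\mu=\mu,\qquad e^{S_n\varphi}\le C_0e^{-c_0n}\ \text{ on }J,
\end{equation}
with $c_0>0$. We extend $\varphi$ to a H\"older function on $\widehat\C$.

The measure $\mu$ is ergodic with positive entropy, so it has no atoms. If $\chi\ge0$ is continuous and not identically zero on $J$, topological exactness gives $N\ge 1$ with $\LL^N\chi>0$ on $J$. In particular $\operatorname{supp}\mu=J$.

We also use a theorem of Eremenko and van Strien \cite[Corollary 1 and the comment after it]{ES11}:
\begin{equation}\label{curve}
\text{\emph{if a nonempty open subset of $J$ lies in a smooth curve, then $J$ lies in a circle.}}
\end{equation}

\subsection{Conformal systems}

Let $\K$ be $\R$ or $\C$, and let $d=\dim_\R\K$. Let $\D$ be the unit disc and $U=2\D$. When $\K=\R$, all holomorphic functions on $U$ that serve as maps or phases are required to be real on the real axis. Let $\HH$ be the set of univalent holomorphic functions on $U$, and put $\|h\|=\sup_\D|h'|$.

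\begin{definition}
A \emph{system} is a finite or countable family $(g_a)$ in $\HH$, with a positive probability vector $(p_a)$, such that:
\begin{itemize}
\item[(S1)] $g_a(U)\subset\D$ and $\sup_U|g_a'|\le1/4$;
\item[(S2)] $\sum_ap_a\|g_a\|^{-\eta}<\infty$ for some $\eta>0$;
\item[(S3)] the stationary measure $\nu=\sum_ap_a(g_a)_*\nu$ on $\Db\cap\K$ has no atoms and, if $\K=\C$, is not carried by a curve $\{\Re h=0\}$ with $h\in\HH$.
\end{itemize}
A meromorphic function $\Phi$ \emph{linearizes} the system if every $\Phi\circ g_a$ is an affine function of $\Phi$. In particular, constants do. The system is \emph{linear} if some $\psi\in\HH$ linearizes it, and \emph{nonlinear} otherwise.
\end{definition}

The following statement is proved in Sections 3--5. Compactness refers to locally uniform convergence on $U$.

\begin{theorem}\label{osc}
Fix a system, a nonzero polynomial $Q$, and a compact set $\GG$ of holomorphic functions on $U$. Assume that no phase $\Phi=G/Q$ with $G\in\GG$ linearizes the system. Let $u$ be H\"older on $\Db$. Then there are $C,\kappa>0$ such that
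$$\Big|\int\e(\lambda\Phi)\,u\,d\nu\Big|\le C|\lambda|^{-\kappa}$$
for all these phases and all nonzero $\lambda\in\K$.
\end{theorem}

\subsection{Regeneration times}

From now on we take $\K=\R$ if $J$ lies in a circle, and $\K=\C$ otherwise. In the first case we only use M\"obius coordinates in which $J\subset\R\cup\{\infty\}$. Then $f$ is real. So is any inverse branch on a disc centred at $0\in J$, since it sends $0$ to $J$.

\begin{proposition}\label{regen}
Let $\chi(x)=\frac12\max(0,1-|x|)$. In a suitable M\"obius coordinate with $0\in J$, the measure $\nu=\chi\mu/\int\chi\,d\mu$ is the stationary measure of a system made of inverse branches of iterates of $f$.
\end{proposition}

\begin{proof}
Choose $\ell$ with $2(\deg f)C_0\sum_{j\ge\ell}e^{-c_0j}\le1/4$. Choose the coordinate so that $0\in J$ and $4\D$ contains no critical value of $f^\ell$. Put $\theta=e^{-c_0/4}$, and let $A$ be a large constant.

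Let $(x_n)_{n\in\mathbb Z}$ be the stationary Markov chain with marginal $\mu$ that jumps from $x$ to $y\in f^{-1}(x)$ with probability $e^{\varphi(y)}$. Almost surely it avoids the grand orbits of the critical points. Given the chain, draw independent variables $s_n$ uniform in $[0,e^{\varphi(x_n)}]$ and $t_n$ uniform in $[0,1]$. Call $n$ \emph{marked} if $t_n<\chi(x_n)$.

For marked $n$, let $g_{n,j}$ be the germ of $f^{-j}$ sending $x_n$ to $x_{n+j}$. We say that $n$ \emph{fails at step $j$} if $j\ge1$ is the first index violating one of these conditions:
\begin{itemize}
\item[(a)] $g_{n,j}$ extends univalently to $4\D$, and its image has spherical area at most $A\theta^{2j}$;
\item[(b)] with $V_{n,j}=g_{n,j}(3\D)$, we have $s_{n+j}\le\inf_{V_{n,j}}e^\varphi$ and $t_{n+j}\notin[\inf_{V_{n,j}}\chi,\sup_{V_{n,j}}\chi]$.
\end{itemize}
A marked time that never fails is a \emph{regeneration}. The length-area inequality \cite[Appendix]{BrD01} bounds $(\operatorname{diam}g(3\D))^2$ by a constant times the area of $g(4\D)$. So (a) implies $\operatorname{diam}V_{n,j}\lesssim\theta^j$.

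\emph{Step 1: failure has exponential tails.} Condition on the past up to a marked time. Distinct univalent branches of $f^{-j}$ on $4\D$ have disjoint images, and each is followed with probability at most $C_0e^{-c_0j}$.

Univalence can first fail at step $j$ only if $j>\ell$ and the image of the previous branch contains a critical value of $f$. This concerns fewer than $2\deg f$ branches of $f^{-(j-1)}$. The area bound fails for $O(A^{-1}\theta^{-2j})$ univalent branches. Hence (a) first fails at step $j$ with probability $O(e^{-c_0j/2})$. For large $A$, it holds forever with probability at least $1/2$.

Given a path satisfying (a) up to step $j$, condition (b) fails at that step with probability at most $\min(1-c,Ce^{-cj})$. Here we use that $\varphi$ and $\chi$ are H\"older and that $\chi\le1/2$. Thus failure at step $j$ has probability $O(e^{-cj})$, and the probability of never failing is bounded below.

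\emph{Step 2: regenerations are frequent.} Fix $N$ with $\LL^N\chi\ge c$ on $J$. A \emph{trial} consists in waiting $N$ steps and, if the time reached is marked, waiting until it fails. When a trial ends we start another. Each trial has a conditional probability bounded below of never ending, in which case it has produced a regeneration. The lengths of the trials that end have uniform exponential tails. So $\E[e^{\beta\cdot\mathrm{length}};\ \text{the trial ends}\mid\text{past}]\le1-c$ for some small $\beta>0$.

It follows that an interval of length $n$ contains no regeneration with probability $O(e^{-cn})$. Therefore, for any fixed $n_0$, the $n_0$-th regeneration $\tau$ after time $0$ has an exponential tail.

\emph{Step 3: independence.} Let $R$ be the event that $0$ is a regeneration. Suppose $0$ is marked, and restrict to the event that it does not fail up to step $n$. There, the conditional law of $(g_{0,j},s_j,t_j)_{j\le n}$ given $x_0$ is the product of counting measure and Lebesgue measure, restricted to the set defined by (a) and (b). Indeed, the density $e^{-\varphi(x_j)}$ of $s_j$ cancels the transition probability. This law does not depend on $x_0$. Letting $n\to\infty$, we find that, given $R$, the point $x_0$ has law $\nu$ and is independent of the sequence $(g_{0,j},s_j,t_j)_{j\ge1}$.

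On $R$, this sequence determines the later regenerations. By (b), a time $n\ge1$ is marked exactly when $t_n<\inf_{V_{0,n}}\chi$. In that case $V_{0,n}\subset\D$, and $g_{n,j}=g_{0,n+j}\circ g_{0,n}^{-1}$ on $V_{0,n}$. Hence, given $R$, the branch $g=g_{0,\tau}$ is independent of $x_0$.

The shift by $\tau$ is an iterate of the first return map to $R$, so it preserves $\Pp(\cdot\mid R)$. Thus $x_\tau=g(x_0)$ also has law $\nu$. This is the stationarity relation, with the law of $g$ as probability vector.

Finally, $g(3\D)\subset\D$ has diameter $O(\theta^{n_0})$, which gives (S1) for large $n_0$. Since $f$ is Lipschitz on the sphere, $\|g\|\ge ce^{-C\tau}$, which gives (S2). Property (S3) follows from \eqref{curve}.
\end{proof}

\subsection{Reduction to oscillatory integrals}

\begin{proof}[Proof of Theorem \ref{main1}, assuming Theorem \ref{osc}]
Work in the coordinate of Proposition \ref{regen}, and let $M$ be the M\"obius map back to the original one. Choose $N$ with $\LL^N\chi>0$ on $J$, and put
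$$\Phi=M\circ f^N,\qquad u=\frac{\int\chi\,d\mu}{(\LL^N\chi)\circ f^N}.$$
The function $u$ is H\"older on $J$, and we extend it to $\Db$. By \eqref{norm}, the equilibrium state in the original coordinate is $\Phi_*(u\nu)$.

No nonconstant rational function $\Psi$ linearizes the system. Indeed, suppose $\Psi\circ g_a=\alpha\Psi+\beta$ for a branch $g_a$ of $f^{-n}$. Then $\Psi=\alpha\,\Psi\circ f^n+\beta$, which is impossible by comparing degrees.

If $\K=\C$, apply Theorem \ref{osc} to the single phase $\Phi$. If $J$ lies in a line, we may take that line to be $\R$. Then $\Phi$ is real, and we do the same. If $J$ lies in a round circle, use the real rational phases
\begin{equation}\label{omega}
\Phi_\omega(x)=\tfrac12\big(\omega\Phi(x)+\overline{\omega\Phi(\overline x)}\big),\qquad|\omega|=1,
\end{equation}
which equal $\Re(\omega\Phi)$ on $\R$. They have a common denominator and a compact family of numerators. None is constant, because $\Phi(\R)$ is not contained in a line.
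\end{proof}

\section{Some orders of magnitude}

Fix a system. For a word $\w=a_1\dots a_n$ put $g_\w=g_{a_1}\circ\dots\circ g_{a_n}$ and $x_\w=g_\w(0)$. We often omit the symbol $\circ$. Random words have independent letters of law $(p_a)$, and the letter $X$, with or without decorations, denotes a variable of law $\nu$.

A \emph{stopping word} is a prefix of a random sequence cut at a stopping time. If $\w$ is a stopping word and $X$ is independent of it, then $g_\w(X)$ has law $\nu$. A concatenation of independent stopping words is a stopping word. The stopping word \emph{at scale $r$} is the shortest prefix with $\|g_\w\|\le r$.

Write $\NN_h=h''/h'$ and $\NN_\w=\NN_{g_\w}$, so that $\NN_{hg}=\NN_g+g'\cdot\NN_h\circ g$. Koebe's distortion theorem gives, uniformly for $h\in\HH$ and $x,y\in\frac32\D$,
$$|h'(x)|\asymp\|h\|,\qquad|h(x)-h(y)|\asymp\|h\|\,|x-y|,\qquad|\NN_h(x)|+|\NN_h'(x)|\lesssim1 .$$
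In particular $c\|h\|\|g_a\|\le\|hg_a\|\le\|h\|/4$. The set $\HH_1=\{h\in\HH:h(0)=0,\ \|h\|=1\}$ is compact.

\begin{lemma}\label{basic}
The following hold uniformly in $h\in\HH$.
\begin{itemize}
\item[(i)] If $r<\|h\|$ and $\w$ is the shortest prefix with $\|hg_\w\|\le r$, then $\E(r/\|hg_\w\|)^{\eta/2}\lesssim1$.
\item[(ii)] If $\w$ is a random word of length $n$, then $\E\|g_\w\|^{-\eta}\le C^n$.
\item[(iii)] $\Var\Re(\xi h(X))\gtrsim|\xi|^2\|h\|^2$ for $\xi\in\K$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r_n=\|hg_{a_1\dots a_n}\|$, so that $r_{n+1}\le r_n/4$. By (S2) and Markov's inequality applied to the letter $a_{n+1}$,
$$\Pp(\|hg_\w\|<r/t)\le\sum_n\Pp(r_n>r,\ r_{n+1}<r/t)\lesssim t^{-\eta}\,\E\sum_{n:\,r_n>r}(r/r_n)^\eta\lesssim t^{-\eta}.$$
This gives (i). Part (ii) follows from $\|g_\w\|\ge c^n\prod\|g_{a_i}\|$. Part (iii) follows from (S3) and the compactness of $\HH_1$.
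\end{proof}

\begin{lemma}\label{frost}
There is $s_0>0$ with the following properties.
\begin{itemize}
\item[(i)] $\nu(B(z,\sigma))\lesssim\sigma^{s_0}$ for all $z$ and all $\sigma>0$.
\item[(ii)] If the system is nonlinear and $\w$ is a random word of length $n$, then $\Pp(|\NN_\w(x)-z|\le\sigma)\lesssim\sigma^{s_0}$ for all $x\in\Db$, $z\in\C$ and $\sigma\ge4^{-n}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $F(\sigma)=\sup_z\nu(B(z,\sigma))$. Since $\nu$ has no atoms, $F(\tau)\le1-\tau$ for some $\tau>0$. Let $\w$ be a random word of a large fixed length, and let $\sigma\le\tau/2$. If $g_\w(\Db)$ meets $B(z,\sigma)$, then it lies in $B(z,\tau)$, and such words have total probability at most $1-\tau$. Hence
\begin{equation}\label{rec}
F(\sigma)\le\sup_{\Pp(E)\le1-\tau}\E\big[1_E\,F(C\sigma/\|g_\w\|)\big],
\end{equation}
with $C\ge1$. Choose $s_0$ so small that $\E(C/\|g_\w\|)^{s_0}\le1+\tau/2$. For $\sigma_1>0$, the finite number $K=\sup_{\sigma\ge\sigma_1}\sigma^{-s_0}F(\sigma)$ then satisfies $K\le\max((2/\tau)^{s_0},(1-\tau/2)K)$. So $K\le(2/\tau)^{s_0}$, whatever $\sigma_1$ is.

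(ii) For a left-infinite word $\omega=\dots a_2a_1$, the functions $\NN_{a_n\dots a_1}$ converge on $U$, at rate $O(4^{-n})$, to a limit $\NN_\omega$ (compare \cite{ARW24}). By compactness of $\HH_1$, we have $\NN_\omega=\NN_{\psi_\omega}$ for some $\psi_\omega\in\HH_1$. Moreover
\begin{equation}\label{cocycle}
\NN_{\omega\w}=\NN_\w+g_\w'\cdot\NN_\omega\circ g_\w .
\end{equation}
Let $Z$ be the closed set of points $x\in\Db$ at which $\NN_\omega(x)$ does not depend on $\omega$. By \eqref{cocycle}, $g_a(Z)\subset Z$. If $Z$ were nonempty, it would contain the infinite set $\operatorname{supp}\nu$. All the $\NN_\omega$ would then equal a single $\NN_\psi$, and \eqref{cocycle} would give $\NN_{\psi g_a}=\NN_\psi$ for all $a$. The system would be linear. So $Z$ is empty.

Since $\NN_\omega$ depends continuously on $\omega$, the random variable $\NN_\omega(x)$ is not almost surely constant, for any $x\in\Db$. Put $F(\sigma)=\sup_{x\in\Db,\,z}\Pp(|\NN_\omega(x)-z|<\sigma)$. By equicontinuity and compactness, $F(\tau)\le1-\tau$ for some $\tau>0$. Now \eqref{cocycle} yields \eqref{rec} exactly as before, so $F(\sigma)\lesssim\sigma^{s_0}$ after decreasing $s_0$. Finally, $\NN_\w=\NN_{\omega\w}+O(4^{-n})$.
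\end{proof}

We also need a standard consequence of Jensen's formula and Harnack's inequality. Consider a compact family of holomorphic functions on $U$ that does not contain $0$. Then there is $n_*$ such that each member $A$ has a set $Z_A$ of at most $n_*$ points with
\begin{equation}\label{loj}
|A(y)|\gtrsim\min(1,\dist(y,Z_A))^{n_*}\qquad\text{for }|y|\le3/2 .
\end{equation}

Let $\Phi=G/Q$ be a phase as in Theorem \ref{osc}. A word $\w$ of length $n\ge3$ is \emph{regular} if $\Phi$ is holomorphic on the disc $B(x_\w,2\cdot4^{-n})\supset g_\w(U)$, and $|\Phi'|$, $|\Phi'|^{-1}$, $|\Phi''|$ are at most $2^{n/2}$ there. In that case $\Phi$ is univalent on this disc, and
\begin{equation}\label{reg}
\Phi g_\w\in\HH,\qquad2^{-n/2}\|g_\w\|\le\|\Phi g_\w\|\le1,\qquad|\NN_{\Phi g_\w}-\NN_\w|\le2^{-n}.
\end{equation}
Apply \eqref{loj} to $Q$ and to $G'Q-GQ'$, and Lemma \ref{frost}(i) to $g_\w(X)$. This shows that a random word of length $n$ is regular with probability $1-O(e^{-cn})$, uniformly in $\Phi$.

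\section{The flattening phenomenon}

\subsection{A key estimate}

\begin{proposition}\label{flat}
Let $0<\eps<1$ and let $k$ be large in terms of $\eps$. For independent $X_1,\dots,X_k$, all $h_i\in\HH$ with $\|h_i\|=1$, and $0<\sigma\le1$,
$$\sup_{x\in\K}\Pp\Big(\Big|\sum_{i=1}^kh_i(X_i)-x\Big|\le\sigma\Big)\lesssim_k\sigma^{d-2\eps}.$$
\end{proposition}

\begin{proof}
Put $M=\sqrt k$, $\gamma=2d/k$ and $p=d/\eps$. For $\mathbf h=(h_1,\dots,h_k)\in\HH^k$, let
$$S_{\mathbf h}=\sum_i\big(h_i(X_i)-\E h_i(X_i)\big),\qquad W_r(\mathbf h)=\prod_i(r/\|h_i\|)^\gamma .$$
We prove by induction on $n$ that, if $r=M^n\sigma$ and all $\|h_i\|\le r$, then
\begin{equation}\label{ind}
\Pp(|S_{\mathbf h}-x|\le\sigma)\le e^{2k+1}\,(AM^{\eps-d})^n\,W_r(\mathbf h)\,e^{-|x|/(Mr)},
\end{equation}
with $A$ independent of $k$. The proposition follows by taking $k$ so large that $A\le M^\eps$, and $n$ such that $1\le r<M$.

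The case $n=0$ holds because $|S_{\mathbf h}|\le2k\sigma$ and $W_r\ge1$. For $n\ge1$, put $r'=r/M$. Write $X_i=g_{\w_i}(X_i')$, where $\w_i$ is the shortest, possibly empty, prefix for which $h_i^*=h_ig_{\w_i}$ has norm at most $r'$. Then $S_{\mathbf h}=Z+S_{\mathbf h^*}$, where $Z=\sum Z_i$ and $Z_i=\E[h_i(X_i)\mid\w_i]-\E h_i(X_i)$. The $Z_i$ are independent, centred and bounded by $2r$.

Apply the induction hypothesis conditionally on the words. Since $Mr'=r$ and $M\ge2$, it remains to prove
\begin{equation}\label{step}
\E\big[e^{-|x-Z|/(2r)}\;e^{|Z|/(Mr)}\;W_{r'}(\mathbf h^*)\big]\le AM^{\eps-d}\,W_r(\mathbf h).
\end{equation}
We use H\"older's inequality with exponents $p/(p-1)$, $2p$, $2p$. Below, implied constants do not depend on $k$. By Hoeffding's inequality, the second factor has $L^{2p}$ norm $O(1)$.

For the third factor, let $o_i=\min(M,r/\|h_i\|)$, and let $o\in[1,M]$ be a median of the $o_i$. For large $k$ we have $2p\gamma\le\eta/2$. Independence, Jensen's inequality and Lemma \ref{basic}(i) then give
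$$\|W_{r'}(\mathbf h^*)\|_{2p}\le C^{k\gamma}\prod_i\max(1,r'/\|h_i\|)^\gamma=C^{2d}\,W_r(\mathbf h)\prod_io_i^{-\gamma}\lesssim W_r(\mathbf h)\,o^{-d}.$$

For the first factor, we claim that $\sup_y\Pp(|Z-y|\le r)\lesssim(o/M)^d$. This is trivial unless $o/M$ is smaller than a small constant. In that case at least $k/2$ indices satisfy $\|h_i\|\ge r/o$, which is much larger than $r'$. For these indices, Lemma \ref{basic}(iii) gives
$$\Var\Re(\xi Z_i)\ge(c\|h_i\|^2-4r'^2)|\xi|^2\gtrsim|\xi|^2r^2/o^2 .$$
For $|\xi|\le c/r$ we have $|\E\,\e(\xi Z_i)|\le\exp(-c\Var\Re(\xi Z_i))$. Esseen's inequality \cite[Lemma 7.17]{TV06} now gives
$$\sup_y\Pp(|Z-y|\le r)\lesssim r^d\int_{|\xi|\le c/r}|\E\,\e(\xi Z)|\,d\xi\lesssim r^d\int_\K e^{-ck|\xi|^2r^2/o^2}d\xi\lesssim(o/M)^d .$$
This proves the claim. The first factor therefore has $L^{p/(p-1)}$ norm $O((o/M)^{d-\eps})$. Multiplying the three bounds gives \eqref{step}.
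\end{proof}

\begin{lemma}\label{sparse}
For every $\eps>0$ there is $\tau>0$ with the following property. For all large $T$ and all $h\in\HH$ with $\|h\|=1$, the set $\{\xi\in\K:|\xi|\le T,\ |\widetilde{h_*\nu}(\xi)|>T^{-\tau}\}$ can be covered by $T^\eps$ unit balls.
\end{lemma}

\begin{proof}
Apply Proposition \ref{flat} with $\eps/4$ in place of $\eps$, with $k$ even and $h_i=(-1)^ih$. Integrating against a Gaussian gives $\int_{|\xi|\le2T}|\widetilde{h_*\nu}|^k\lesssim T^{\eps/2}$. The function $|\widetilde{h_*\nu}|$ is uniformly Lipschitz. So each point of a $1$-separated subset of our set contributes at least $cT^{-(k+d)\tau}$ to this integral. Take $\tau=\eps/(4(k+d))$.
\end{proof}

\subsection{Proof of Theorem \ref{osc}, assuming non-concentration}

The remaining input is proved in Section 5.

\begin{proposition}\label{nc}
In the setting of Theorem \ref{osc}, there are $C_1,c_1>0$ with the following property. Let $n$ be even, and let $\w,\w'$ be independent random words of length $n$, independent of $X$. Then, uniformly in $\Phi$,
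$$\Pp\big(|(\Phi g_\w)'(X)-(\Phi g_{\w'})'(X)|\le e^{-C_1n}\big)\lesssim e^{-c_1n}.$$
\end{proposition}

Let $|\lambda|$ be large, and let $n$ be an even integer nearest to $(\log|\lambda|)/(5C_1)$. Let $\w,\w'$ have length $n$, and let $\cc$ be the stopping word at scale $|\lambda|^{-2/3}$. Put $X=g_\cc(X')$ and $X^*=g_\cc(X'')$, where $\w,\w',\cc,X',X''$ are independent. The integral to be bounded is
$$I=\E\big[u(g_\w X^*)\,\e(\lambda\Phi(g_\w X^*))\big].$$
If $\w$ is regular, \eqref{reg} gives
$$\lambda\Phi(g_\w X^*)=\lambda\Phi(g_\w X)+\lambda(\Phi g_\w)'(X)(X^*-X)+O(|\lambda|^{-1/3}).$$
Also $u(g_\w X^*)=u(g_\w X)+O(|\lambda|^{-c})$. Let $\nu_\cc=(g_\cc/\|g_\cc\|)_*\nu$ and $\xi_\w=\lambda\|g_\cc\|(\Phi g_\w)'(X)$. Integrating first in $X''$, we obtain
$$|I|\lesssim\E\big[1_{\w\text{ regular}}\,|\widetilde{\nu_\cc}(\xi_\w)|\big]+|\lambda|^{-c}.$$

For regular $\w$ we have $|\xi_\w|\le|\lambda|$, so Lemma \ref{sparse} applies with $T=|\lambda|$. Given $(\cc,X)$, the probability that $\xi_\w$ lies in a given unit ball is at most $\Pp(|\xi_\w-\xi_{\w'}|\le2\mid\cc,X)^{1/2}$. By Jensen's inequality,
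$$|I|\lesssim|\lambda|^{-\tau}+|\lambda|^\eps\,\Pp(|\xi_\w-\xi_{\w'}|\le2)^{1/2}+|\lambda|^{-c}.$$
If $|\xi_\w-\xi_{\w'}|\le2$, then either $\|g_\cc\|<|\lambda|^{-3/4}$, or the two derivatives differ by at most $2|\lambda|^{-1/4}\le e^{-C_1n}$. By Lemma \ref{basic}(i) and Proposition \ref{nc}, this has probability $O(|\lambda|^{-\kappa_1})$, with $\kappa_1>0$ independent of $\eps$. Taking $\eps=\kappa_1/4$ proves Theorem \ref{osc}. \qed

\section{Non-concentration of derivatives}

We prove Proposition \ref{nc}. Put $\Delta=(\Phi g_\w)'(X)-(\Phi g_{\w'})'(X)$. Call an event \emph{negligible} if its probability is $O(e^{-cn})$. Outside a negligible event, both words are regular and, by Lemma \ref{basic}(ii), $\|g_\w\|$ and $\|g_{\w'}\|$ are at least $e^{-Cn}$.

\subsection{Nonlinear systems}

Fix regular words $\w,\w'$. Put $\Gamma=(\Phi g_\w)'/(\Phi g_{\w'})'$ and $\NN=\Gamma'/\Gamma=\NN_{\Phi g_\w}-\NN_{\Phi g_{\w'}}$. Then $|\NN|+|\NN'|\lesssim1$ on $\Db$. Let $\tau=2^{-n/2}$ and $\sigma=\tau^{1+3/s_0}$, and consider
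$$E=\{x\in\Db:\ |\Gamma(x)-1|\le\sigma,\ |\NN(x)|\ge\tau\}.$$
Suppose $x,x'\in E$ and $|x-x'|\le c\tau$. The integral of $\NN$ along $[x,x']$ has modulus between $\tau|x-x'|/2$ and $1$, and its exponential is $1+O(\sigma)$. Hence $|x-x'|\lesssim\sigma/\tau$. So $E$ is covered by $O(\tau^{-2})$ balls of radius $O(\sigma/\tau)$, and $\nu(E)\lesssim\tau$ by Lemma \ref{frost}(i).

Next, condition on $X$ and $\w'$. By \eqref{reg} and Lemma \ref{frost}(ii), the event $|\NN(X)|<\tau$ is negligible. Thus, outside a negligible event, $|\Gamma(X)-1|>\sigma$, and then $|\Delta|\ge\sigma|(\Phi g_{\w'})'(X)|\ge e^{-Cn}$.

\subsection{Linear systems}

Suppose that $\psi g_a=r_a\psi+t_a$ with $\psi\in\HH$. Then $|r_a|\le1/4$, and the product $r_\w$ of the $r_a$ along $\w$ satisfies $|r_\w|\asymp\|g_\w\|$. Put $y=g_\w(X)$, $A=G'Q-GQ'$ and $B=Q^2\psi'$. The chain rule gives
$$\Delta\,B(y)=\alpha A(y)-\beta B(y),\qquad\alpha=r_\w\psi'(X),\quad\beta=(\Phi g_{\w'})'(X).$$
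The functions $A$ and $B$ are linearly independent. Otherwise $\Phi$ would be an affine function of $\psi$, and would linearize the system. So \eqref{loj} applies to the family of all $\alpha'A-\beta'B$ with $G\in\GG$ and $|\alpha'|^2+|\beta'|^2=1$. We get
\begin{equation}\label{lin}
|\Delta|\gtrsim|r_\w|\min(1,\dist(y,Z))^{n_*},
\end{equation}
where $Z$ has at most $n_*$ points and depends only on $\Phi$, $r_\w$, $X$ and $\w'$.

Since $\nu$ has no atoms, two letters $a,b$ have different fixed points. Then $\psi g_{ab}-\psi g_{ba}$ is a nonzero constant $v$. Cut $\w$ into $n/2$ consecutive pairs of letters, and call a pair \emph{special} if it is $ab$ or $ba$. Condition on $X$, on $\w'$, on the positions of the special pairs, and on all the other pairs. This fixes $r_\w$, $Z$ and the number $K$ of special pairs. The $2^K$ orderings of the special pairs remain equally likely.

Reversing a special pair in position $i$ changes $\psi(y)$ by $\pm R_iv$, where $R_i$ is the product of the ratios of the preceding letters. Since $|R_{i+1}|\le|R_i|/16$, the $2^K$ values of $y$ are $c|r_\w|$-separated. So $\dist(y,Z)<c|r_\w|/2$ has conditional probability at most $n_*2^{-K}$. As $K$ is binomial, $\E2^{-K}\le e^{-cn}$. By \eqref{lin}, $|\Delta|\gtrsim|r_\w|^{n_*+1}\ge e^{-Cn}$ outside a negligible event.

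This proves Proposition \ref{nc}, and with it Theorems \ref{osc} and \ref{main1}. \qed

\section{An explicit exponent}

\subsection{Statement and reduction to a horseshoe}

\begin{theorem}\label{expl}
Consider a finite nonlinear system with $\nu(B(z,\sigma))\lesssim\sigma^s$, where $0<s\le d$. Let $\GG$ be a compact set of holomorphic functions on $U$. Assume that, uniformly in $\Phi\in\GG$ and $\sigma>0$, the set $\{x\in\Db\cap\K:|\Phi'(x)|\le\sigma\}$ is covered by $O(1)$ balls of radius $O(\sigma)$. Then $\operatorname{supp}\nu$ carries a probability measure $\nu^*$ such that
$$\Big|\int\e(\lambda\Phi)\,d\nu^*\Big|\lesssim|\lambda|^{-s^2/2000}\qquad(\Phi\in\GG,\ \lambda\in\K\setminus\{0\}).$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main2}, assuming Theorem \ref{expl}]
The result is classical if $J$ is the sphere, a circle or an arc of a circle, so we exclude these cases. Fix $0<s<s'<\delta$.

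Choose a finite repelling periodic point outside the forward orbits of the critical points, and send it to $0$ by a M\"obius coordinate. After rescaling, the inverse branch fixing $0$ contracts $3\D$ to $0$, and the map $M$ back to the original coordinate is holomorphic on $3\D$. The iterated preimages of $0$ are dense in $J$, and $0$ is not a critical value of any iterate. Hence
\begin{equation}\label{into}
\text{every open set meeting $J$ contains the image of $3\D$ under some inverse branch.}
\end{equation}

Let $Y\subset J$ be an expanding compact set with $\dim_HY>s'$, and choose $N$ with $f^N(\D)\supset J$. By countable stability of dimension, there is a small disc $B$ with the following properties. First, $\dim_H(Y\cap B)>s'$. Second, on the doubled disc $2B$ there is a branch $g_*$ of $f^{-N}$ whose image has compact closure in $\D$. Third, $J'=(J\cap\D)\setminus\overline{g_*(2B)}$ is nonempty.

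For small $\rho$, choose at least $\rho^{-s'}$ points $x\in Y\cap B$ that are $\rho$-separated. By uniform expansion, for each of them there is a branch of some $f^{-n}$ with these properties. It is defined on a ball of fixed radius around $f^n(x)$, its derivative is $\asymp\rho$, and its image lies in $B(x,\rho/3)$. Precompose it with one of finitely many branches given by \eqref{into}, and postcompose it with $g_*$. We obtain at least $\rho^{-s'}$ branches $g_a:3\D\to g_*(2B)$ with disjoint images and $\|g_a\|\asymp\rho$. For small $\rho$ they satisfy (S1), and $\sum_a(\inf_\D|g_a'|)^s\ge1$.

If $\K=\C$, then by \eqref{curve} no curve $\{\Re h=0\}$ with $h\in\HH$ contains $J'$. By compactness of $\HH_1$, there are finitely many small disjoint discs centred on $J'$ such that no such curve meets them all. Using \eqref{into}, we add to the family one branch into each of these discs.

Choose $p_a$ proportional to $(\inf_\D|g_a'|)^s$, so that $p_a\le(\inf_\D|g_a'|)^s$. The cylinder of a word $\w$ then has mass at most $\|g_\w\|^s$. The sets $g_a(\Db)$ are disjoint, so a ball of radius $\sigma$ meets $\operatorname{supp}\nu$ inside a single cylinder with $\|g_\w\|\lesssim\sigma$. Thus we have a system with $\nu(B(z,\sigma))\lesssim\sigma^s$ and $\operatorname{supp}\nu\subset J$.

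This system is nonlinear. Suppose that $\psi g_a=A_a\psi$ with $A_a$ affine, where $g_a$ is a branch of $f^{-n_a}$. Fix two letters $a\ne b$. The relation $f^{n_a}\circ\Psi=\Psi\circ A_a^{-1}$ extends $\Psi=\psi^{-1}$ meromorphically to $\C$. Up to a translation, $\Psi$ is the Poincar\'e function of $f^{n_a}$ at the fixed point of $g_a$. By analytic continuation the same relation holds for $b$, so
$$\Psi\circ A_a^{-1}A_b^{-1}=f^{n_a+n_b}\circ\Psi=\Psi\circ A_b^{-1}A_a^{-1}.$$
These two affine maps differ by a nonzero translation, so $\Psi$ is periodic. Ritt's theorem \cite{Ri22} (see also \cite[Lemma 2]{ES11}) says that a rational map with a periodic Poincar\'e function is a Latt\`es map, or is conjugate to a power map or to plus or minus a Chebyshev polynomial. Then $J$ is the sphere, a circle or an arc, which we excluded.

Apply Theorem \ref{expl} with $\GG=\{M\}$ if $\K=\C$, or if $J$ lies in a line, which we take to be $\R$. If $J$ lies in a round circle, take for $\GG$ the phases \eqref{omega} built from $\Phi=M$. By curvature, $|\Phi_\omega'|+|\Phi_\omega''|\gtrsim1$ on $[-1,1]$, which gives the hypothesis on $\GG$. The measure $M_*\nu^*$ shows that $\dim_FJ\ge s^2/1000$. Now let $s\to\delta$.
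\end{proof}

\subsection{Entropy of derivatives}

Fix a system as in Theorem \ref{expl}. For a random variable $Z$ in $\K$, let $H_m(Z)$ be the Shannon entropy of the cell containing $Z$ in the grid of mesh $e^{-m}$. Moving $Z$ by $O(e^{-m})$ changes $H_m(Z)$ by $O(1)$. An \emph{$m$-word} is a stopping word at scale $e^{-m}$. Since the alphabet is finite, its map has norm $\asymp e^{-m}$ and its length is $O(m)$.

Let $D_a$ be a holomorphic logarithm of $g_a'$. If $\K=\R$, take instead the logarithm of $\pm g_a'$ that is real on the real axis. Extend this to words by $D_{\vv\w}=D_\vv\circ g_\w+D_\w$. Then $D_\w'=\NN_\w$ is uniformly bounded on $\Db$.

\begin{definition}
Fix integers $N$ and $n_0$. An \emph{$m$-chain with $N$ links} is a word
$$\w=\vv_0\,(\uu_1\bb_1\vv_1)\cdots(\uu_N\bb_N\vv_N)$$
made of independent pieces, where the $\vv_i$ and $\bb_i$ are $m$-words and the $\uu_i$ are random words of length $n_0$. Its \emph{frame} $\FF$ consists of the $\vv_i$ and the $\uu_i$. We set
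$$Z_N=\sum_{i=1}^NY_i,\qquad Y_i=D_{\vv_{i-1}\uu_i\bb_i}(x_{\vv_i}).$$
The chain is \emph{$t$-light} if the cell of mesh $e^{-m}$ containing $Z_N$ has conditional probability at most $e^{-tm}$ given $\FF$.
\end{definition}

Implied constants may now depend on $N$ and $n_0$, but not on $m$. We have $\|g_\w\|\asymp e^{-(2N+1)m}$. Given $\FF$, the $Y_i$ are independent. Moreover $\Re Z_N$ ranges over an interval of length $O(1)$, and $|Z_N|\lesssim m$. So $Z_N$ takes values in $O(me^{dm})$ cells.

If $P_t$ is the probability of being $t$-light, it follows that
\begin{equation}\label{light}
H_m(Z_N\mid\FF)\le(1-P_t)\,tm+P_t\,dm+O(\log m).
\end{equation}
For $h\in\HH$ and $x\in\Db\cap\K$, the chain rule gives
$$(hg_\w)'(x)=\pm h'(x_{\vv_0})\,g_{\vv_N}'(x)\exp\big(Z_N+O(e^{-m})\big).$$
Hence the normalized derivative $r=e^{(2N+1)m}(hg_\w)'(x)/\|h\|$ has modulus $\asymp1$, and
\begin{equation}\label{deriv}
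\sup_z\ \Pp\big(\w\text{ is $t$-light},\ r\in B(z,e^{-m})\ \big|\ \FF\big)\lesssim m\,e^{-tm}.
\end{equation}

We say that property $(E_k)$ holds if the following is true for all $\eps>0$ and $K>1$. For all large $m$ and all $h_1,\dots,h_k\in\HH$ with norms in $[1/K,K]$,
$$H_m\big(h_1(X_1)+\dots+h_k(X_k)\big)\ge(d-\eps)m,$$
where the $X_i$ are independent.

\begin{lemma}\label{ruzsa}
Assume $(E_k)$. For every $j\ge1$ and $\eps>0$, one can choose $n_0$ so that, for all large $m$,
$$H_m(Z_{jk}\mid\FF)\ge\big((1-2^{-j})d-\eps\big)m .$$
\end{lemma}

\begin{proof}
Write $\mathfrak h_N=H_m(Z_N\mid\FF)$, with $\mathfrak h_0=0$. In a chain with $N+k$ links, let $W=Z_N$ and $A=\sum_{i>N}Y_i$. Define $B$ like $A$, but with each $\uu_i$, $i>N$, replaced by an independent copy $\uu_i'$. Let $\FF'$ consist of $\FF$ and these copies. Given $\FF'$, the variable $W$ is independent of the pair $(A,B)$. With all entropies conditioned on $\FF'$,
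\begin{align*}
2\mathfrak h_{N+k}&\ge H_m(W+A,\,W+B)\ge H_m(A-B)+H_m(W+A\mid A,B)-O(1)\\
&\ge H_m(A-B)+\mathfrak h_N-O(1).
\end{align*}
It therefore suffices to show $H_m(A-B\mid\FF')\ge(d-\eps/2)m$ and to iterate.

The terms $D_{\bb_i}(x_{\vv_i})$ cancel in $A-B$. Put $X_i=g_{\bb_i}(X_i')$ with new independent variables $X_i'$. Then
$$A-B=\sum_{i>N}F_i(X_i)+O(e^{-m}),\qquad F_i=D_{\vv_{i-1}\uu_i}-D_{\vv_{i-1}\uu_i'}.$$
The $X_i$ are independent, have law $\nu$, and are independent of $\FF'$.

We have $F_i'=\NN_{\uu_i}-\NN_{\uu_i'}+O(4^{-n_0})$. By Lemma \ref{frost}(ii), with probability $1-O(k2^{-s_0n_0})$ we have $|F_i'(X_i)|\ge2^{-n_0}$ for all $i$. The constant here does not depend on $n_0$.

Write $X_i=g_{\cc_i}(X_i'')$, where the $\cc_i$ have a fixed length, large in terms of $n_0$. The $F_i''$ are uniformly bounded on $\frac32\D$. So, with at least the same probability, every $F_ig_{\cc_i}$ is univalent with norm in $[1/K,K]$, where $K$ depends only on $n_0$. Condition further on the $\cc_i$ and apply $(E_k)$. Taking $n_0$ large finishes the proof.
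\end{proof}

\begin{lemma}\label{marstrand}
Property $(E_k)$ holds for $k=\lceil d/s\rceil$.
\end{lemma}

\begin{proof}
Theorem \ref{osc} applies to $\GG=\HH_1$, since the system is nonlinear. So for some large $k_0$, the sums in $(E_{k_0})$ have uniformly bounded densities, and $(E_{k_0})$ holds.

Fix $\eps>0$ and $K>1$. By Lemma \ref{ruzsa} there are $N,n_0$ such that $L$-chains satisfy $H_L(Z_N\mid\FF)\ge(d-\eps^2)L$ for all large $L$. By \eqref{light}, such a chain is $(d-\eps)$-light with probability at least $1-\eps-o(1)$ as $L\to\infty$.

Let $S=\sum_{i\le k}h_i(X_i)$, with norms in $[1/K,K]$, and let $\ell\ge(2N+3)L$. Write $X_i=g_{\pp_i\w_i\cc_i}(X_i')$. Here $\pp_i$ is an $(\ell-(2N+2)L)$-word, $\w_i$ is an $L$-chain, $\cc_i$ is an $L$-word, and all are independent. Put
$$r_i=e^{\ell-L}(h_ig_{\pp_i\w_i})'(x_{\cc_i}),\qquad y_i=e^L\big(g_{\cc_i}(X_i')-x_{\cc_i}\big).$$
By Taylor's formula, $S=S_0+e^{-\ell}\sum r_iy_i+O(e^{-\ell-L})$, where $S_0$ depends only on the words. In particular, the words determine $S$ up to $O(e^{-\ell})$. Hence
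\begin{equation}\label{incr}
H_{\ell+L}(S)-H_\ell(S)\ge H_L\Big(\sum r_iy_i\ \Big|\ \text{words}\Big)-O(1)\ge\E[-\log\Pi]-O(1).
\end{equation}
Here $\Pi$ is the conditional probability, given the words, that $|\sum r_i(y_i-y_i^*)|\le2e^{-L}$, and the $y_i^*$ are conditionally independent copies of the $y_i$. The error terms are uniform in $\ell$ and $L$.

Let $\Delta=\max_i|y_i-y_i^*|$, so that $\Delta\lesssim1$. Since $ks\ge d$, the Frostman bound gives $\Pp(\Delta\le\sigma)\lesssim\sigma^d$. Condition on the $\pp_i$, the $\cc_i$, the frames, and all the $y_i,y_i^*$. Take an index $i$ attaining the maximum, and condition also on the other chains. The event defining $\Pi$ now confines $r_i$ to a ball of radius $2e^{-L}/\Delta$. By \eqref{deriv},
$$\E\big[\Pi;\ \text{all }\w_i\text{ are }(d-\eps)\text{-light}\big]\lesssim\E\min\big(1,\ \Delta^{-d}Le^{-(d-\eps)L}\big)\lesssim L^2e^{-(d-\eps)L}.$$
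By Markov's inequality, $\Pi\le e^{-(d-2\eps)L}$ with probability at least $1-k\eps-o(1)$. So, for a fixed large $L$, the increment \eqref{incr} is at least $(d-O_k(\eps))L$. Summing over multiples $\ell$ of $L$ proves $(E_k)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{expl}}

We need a standard bilinear estimate (compare \cite{Bo10}). Let $\pi_1,\pi_2$ be measures of mass at most $1$ on a fixed bounded subset of $\K$. Let $|\Theta|\ge1$ and $Q_i=\sup_z\pi_i(B(z,1/|\Theta|))$. Then
\begin{equation}\label{bil}
\Big|\iint\e(\Theta r_1r_2)\,d\pi_1(r_1)\,d\pi_2(r_2)\Big|^2\lesssim|\Theta|^dQ_1Q_2 .
\end{equation}
Indeed, the left side is at most $\int|\widetilde{\pi_2}(\Theta r)|^2d\pi_1(r)$. Since $\pi_2$ has bounded support, $|\widetilde{\pi_2}|^2$ is dominated by its convolution with a fixed rapidly decreasing function. The integral is therefore $\lesssim Q_1\int|\widetilde{\pi_2}(\xi)|^2(1+|\xi/\Theta|)^{-10}d\xi$, and Plancherel's theorem gives \eqref{bil}.

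\medskip\noindent\emph{The measure.} Set
$$k=\lceil d/s\rceil,\qquad q=8k+2,\qquad\gamma=\frac{sd}{d+4s},\qquad\beta=\frac32-\frac{2\gamma}d,$$
and fix a small $\eps>0$. We use chains with $2k$ links. By Lemmas \ref{marstrand} and \ref{ruzsa}, we can choose $n_0$ so that their entropy is at least $(3d/4-\eps)m$ for large $m$. Call a chain \emph{good} if it is $(3d/4-2\eps)$-light. By \eqref{light}, a chain is good with probability at least $c(\eps)>0$ for all large $m$.

For $j\ge j_0$, with $j_0$ large, \emph{generation $j$} is the concatenation of two independent $2^j$-chains, each conditioned to be good. Its map has norm $\asymp e^{-q2^j}$. Concatenate independent generations $j_0,j_0+1,\dots$, and let $\nu^*$ be the law of the point coded by this infinite word.

Given a large $|\lambda|$, choose $j$ so that $T=\exp(2^j)$ satisfies
$$T^{2q+5}\le|\lambda|<T^{4q+10}.$$

\medskip\noindent\emph{Step 1: the other generations.} Let $\pp$ be the concatenation of the generations before $j$. Then $\|g_\pp\|=T^{-q+o(1)}$, and the law of $\pp$ has density at most $C^j=T^{o(1)}$ with respect to the unconditioned law. By the hypothesis on $\GG$, the event $|\Phi'(x_\pp)|<1/T$ has probability at most $T^{-s+o(1)}$.

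Fix $\pp$ outside this event. Then $h=\Phi g_\pp$ belongs to $\HH$, and
$$T^{q+4-o(1)}\le|\lambda|\,\|h\|\le T^{3q+10+o(1)}.$$
Let $I$ be the conditional expectation of $\e(\lambda\Phi)$ given $\pp$.

Replace the generations after $j+2$ by unconditioned letters. This changes the phase by $O(|\lambda|\|h\|T^{-7q})=O(1/T)$, since $q\ge10$. The infinite word following generation $j$ now has a bounded density $\vartheta$ with respect to the Bernoulli measure, and it is independent of generation $j$. From here on, expectations refer to the unconditioned laws.

Split this infinite word as $\cc\omega$, where $\cc$ is the stopping word at scale
$$\rho=T^{\beta+q}/(|\lambda|\,\|h\|)\le T^{-2}.$$
Let $X'$ be the point coded by $\omega$, and put $y=(g_\cc(X')-x_\cc)/\rho$.

\medskip\noindent\emph{Step 2: linearizing the phase.} Write generation $j$ as $\w\w'$. Let $\vv$ be the last frame word of $\w$, so that $\w=\w^-\vv$. Let $\vv'$ be the first frame word of $\w'$. Define
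$$r_1=T^{4k}\,\frac{(hg_{\w^-})'(g_\vv(x_{\vv'}))}{\|h\|},\qquad r_2=T^{4k+2}\,(g_\vv g_{\w'})'(x_\cc),\qquad\Theta=\lambda\|h\|T^{-q}\rho .$$
Then $|r_1|\asymp|r_2|\asymp1$ and $|\Theta|=T^\beta\le T^{3/2}$. We have $g_{\vv\w'}(x_\cc)=g_\vv(x_{\vv'})+O(T^{-2})$ and $\rho\le T^{-2}$. So Taylor's formula gives
$$\lambda\,hg_{\w\w'}(g_\cc(X'))=\lambda\,hg_{\w\w'}(x_\cc)+\Theta r_1r_2y+O(T^{-1/2}).$$

Condition on $\cc$ and on the two frames. Then $r_1$ depends only on $\w$ and $r_2$ only on $\w'$, so they are independent. Let $\pi_1,\pi_2$ be their laws, each restricted to the event that its chain is good. Up to a fixed factor of modulus $\asymp1$, each $r_i$ is a normalized derivative as in \eqref{deriv}. Hence
\begin{equation}\label{pi}
\sup_z\pi_i(B(z,1/T))\lesssim T^{-3d/4+3\eps}.
\end{equation}
Integrating first in $\omega$, we get
$$|I|\lesssim\E\iint\big|\E_\omega[\vartheta(\cc\omega)\,\e(\Theta r_1r_2y)]\big|\,d\pi_1\,d\pi_2+T^{-1/2}.$$
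Apply the Cauchy--Schwarz inequality and expand the square. Since $\vartheta$ is bounded and does not depend on $r_1,r_2$,
\begin{equation}\label{cs}
|I|^2\lesssim\E\Big|\iint\e\big(\Theta(y-y^*)r_1r_2\big)\,d\pi_1\,d\pi_2\Big|+T^{-1},
\end{equation}
where $y^*$ is an independent copy of $y$ given $\cc$.

\medskip\noindent\emph{Step 3: conclusion.} By the Frostman bound, the event $|y-y^*|<T^{-(1-4\gamma/d)}$ has probability $O(T^{-s(1-4\gamma/d)})=O(T^{-\gamma})$. Outside this event, $|\Theta(y-y^*)|\asymp T^b$ for some $b$ with $|b-1|\le1/2-2\gamma/d$.

By \eqref{pi}, a ball of radius $T^{-b}$ has $\pi_i$-mass $O(T^{d\max(0,1-b)-3d/4+3\eps})$. So \eqref{bil} bounds the square of the double integral in \eqref{cs} by
$$O\big(T^{d|b-1|-d/2+6\eps}\big)=O\big(T^{-2\gamma+6\eps}\big).$$
Thus $|I|^2\lesssim T^{-\gamma+3\eps}$. The event discarded in Step 1 contributes less, since $\gamma<s$. As $4q+10=32k+18$, we conclude that
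$$\Big|\int\e(\lambda\Phi)\,d\nu^*\Big|^2\lesssim|\lambda|^{-(\gamma-3\eps)/(32k+18)}.$$
Finally, $s\le d\le2$ gives $\gamma\ge s/5$ and $32k+18\le32d/s+50\le164/s$. So $\gamma/(32k+18)\ge s^2/820$, and a small enough $\eps$ proves Theorem \ref{expl}. \qed

\appendix
\section{Proof of Proposition \ref{sharp}}

(a) The map $f(z)=z^2+1/4$ preserves the disc $|z|<1/2$, so $|f'|\ge1$ on $J$. Let $\varphi=-3\log|f'|$. Ruelle's inequality $h_f(\mu)\le2\int\log|f'|\,d\mu$ gives $P(\varphi)\le0$. The value $0$ is attained by the Dirac mass at the parabolic fixed point $1/2$.

\medskip
(b) Let $f_c(z)=z^2+c$ with $c\in(-2,0]$. The critical orbit is bounded, so the Julia set is connected. If $\beta$ is the larger real fixed point, then $\beta+c>0$, and the Julia set contains $\pm\beta$ and $\pm i\sqrt{\beta+c}$. So it is not contained in a line. Its harmonic measure $\mu_c$ is the measure of maximal entropy.

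The inverse branches of $f_{-2}^n$ on $\frac32\D$ are the real maps
$$2\cos\theta\longmapsto2\cos\big((\theta+2\pi j)/2^n\big),\qquad0\le j<2^n .$$
Their derivatives on $\Db$ are less than $C2^{-n}$, with $C$ absolute. For large $n$, at least $2^n/4$ of them map $\Db$ into $\D$. Fix such an $n$. For real $c$ close to $-2$, these branches persist as real inverse branches of $f_c^n$ with the same properties. In particular $\mu_c(\D)>0$.

Each branch multiplies $\mu_c$-mass by $2^{-n}$. Composing $m$ of them gives
$$\mu_c\big\{|\operatorname{Im}z|\le(C2^{-n})^m\big\}\ge4^{-m}\mu_c(\D)\qquad(m\ge1).$$
On the other hand, Fourier decay with an exponent $\kappa<1$ implies $\mu_c\{|\operatorname{Im}z|\le r\}\lesssim r^\kappa$. Hence $\kappa\le\log4/(n\log2-\log C)$ for all $c$ close enough to $-2$. Since $n$ is arbitrary, the result follows. \qed

\end{document}
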